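\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Brakke's motion for a multi-phase system]{Convergence to Brakke's motion for a multi-phase Allen--Cahn system}
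\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multi-well Allen--Cahn system formed by $k$ equally competing Gross--Pitaevskii equations converges to an integral Brakke flow. The result holds in every dimension and for all times, for arbitrary non-negative initial data with bounded energy. We also show that non-negative critical points with bounded energy concentrate on stationary integral varifolds.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit as $\eps\to0$ of the solutions of
\begin{equation}\tag{$P_\eps$}\label{P}
\begin{cases}
\eps^2(\pa_t u_i-\Delta u_i)=u_i-u_i^3-\Lambda u_i\sum_{j\ne i}u_j^2 & \text{in }\T^N\times(0,\infty)\\
u_i\ge0,\qquad i=1,\dots,k,
\end{cases}
\qquad\text{with }\Lambda>1,
\end{equation}
where $N\ge2$, $k\ge2$, and $\T^N$ is the flat torus. This is the gradient flow of the energy with density
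\[
e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad
W(u)=\frac{(|u|^2-1)^2}{4}+\frac{\Lambda-1}{2}\sum_{i<j}u_i^2u_j^2 .
\]
In the closed orthant $\R^k_+$ the potential vanishes exactly at the vectors $p_1,\dots,p_k$ of the standard basis, which represent $k$ pure phases. The stationary system describes segregated Bose--Einstein condensates \cite{ABCP,FSS}. The evolution is the phase-field model of grain growth of Chen, Yang and Fan \cite{CY,FC}.

Two phases are joined by a domain wall. Let $g(s,t):=s(s^2-1+\Lambda t^2)$. By \cite{ABCP} there is a solution of
\begin{equation}\label{profile}
\begin{gathered}
a''=g(a,b),\quad b''=g(b,a),\quad a'<0<b'\quad\text{in }\R,\\
(a,b)(-\infty)=(1,0),\qquad (a,b)(+\infty)=(0,1),
\end{gathered}
\end{equation}
and it is unique up to translations \cite{AS,FSS}. We fix it and call $\sigma:=\int_\R(a'^2+b'^2)$ its surface tension. Formal asymptotics \cite{BR} predict that the solutions of \eqref{P} develop a cluster of walls, which move by mean curvature and meet along triple junctions. Such clusters change their topology, so a statement for all times requires a weak notion of motion, such as Brakke's \cite{Bra}.

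For the scalar Allen--Cahn equation, convergence to a Brakke flow is due to Ilmanen \cite{Ilm}. Integrality of the limit was proved by Hutchinson and Tonegawa \cite{HT} for critical points and by Tonegawa \cite{Ton} for the flow. These proofs start from an upper bound of Modica type \cite{Mod} for the discrepancy
\[
\xi_\eps(u):=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps ,
\]
which gives a monotonicity formula. For systems Modica's inequality fails in general \cite{Smy}, and the extension of Ilmanen's theorem to three or more phases is a long-standing problem. Laux and Simon \cite{LS} obtained a weak multi-phase mean curvature flow under the \emph{assumption} that the time-integrated energies converge to the energy of the limit partition. Fischer and Marveggio \cite{FM} proved convergence in dimensions $2$ and $3$, for a class of potentials and well-prepared data, \emph{as long as a strong solution of the limit flow exists}.

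We ask whether a multi-phase system converges to a mean curvature flow when neither hypothesis is made. For \eqref{P} the answer is affirmative. We call a Radon measure $\mu$ \emph{$\sigma$-integral} if $\mu=\sigma\theta\,\cH^{N-1}\llcorner\Sigma$, with $\Sigma$ countably $(N-1)$-rectifiable and $\theta$ taking positive integer values. It has \emph{mean curvature} $H$ if $\int\dv_\Sigma X\,d\mu=-\int H\cdot X\,d\mu$ for all $X\in C^1_c$. Throughout, $\eps$ runs along a sequence tending to $0$.

\begin{theorem}\label{thm:flow}
Let $N\ge2$, $k\ge2$, $\Lambda>1$, and let $u_\eps$ be smooth solutions of \eqref{P} on $\T^N\times[0,\infty)$ with $\int e_\eps(u_\eps(\cdot,0))\le E_0$. Along a subsequence, the following hold.
\begin{itemize}
\item[($i$)] For every $t\ge0$ the measures $e_\eps(u_\eps(\cdot,t))\,dx$ converge to a measure $\mu_t$. Moreover $\xi_\eps(u_\eps)\to0$ in $L^1(\T^N\times(0,T))$ for every $T>0$.
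\item[($ii$)] For a.e.\ $t$ the measure $\mu_t$ is $\sigma$-integral and has mean curvature $H_t$, with $\int_0^\infty\int|H_t|^2\,d\mu_t\,dt\le E_0$.
\item[($iii$)] For all $0\le t_1<t_2$ and all non-negative $\varphi\in C^1(\T^N\times[t_1,t_2])$, Brakke's inequality holds:
\[
\int\varphi\,d\mu_{t}\,\bigg|_{t=t_1}^{t=t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\pa_t\varphi+\nabla\varphi\cdot H_t-\varphi|H_t|^2\big)\,d\mu_t\,dt .
\]
\item[($iv$)] For every $t\ge0$ we have $u_\eps(\cdot,t)\to\sum_i\one_{\Omega_i(t)}\,p_i$ in $L^2$, where the sets $\Omega_i(t)$ have finite perimeter and partition $\T^N$. They satisfy $|\Omega_i(t)\triangle\Omega_i(s)|\le CE_0|t-s|^{1/2}$, and $\sigma\cH^{N-1}\llcorner\bigcup_i\pa^*\Omega_i(t)\le\mu_t$ for a.e.\ $t$.
\end{itemize}
\end{theorem}

The theorem follows from a time-independent statement on approximate solutions. Given an open set $\Omega\subset\R^N$ and smooth maps $u_\eps:\Omega\to\R^k_+$, we write
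\[
\mu_\eps:=e_\eps(u_\eps)\,dx,\qquad f_\eps:=\eps\Delta u_\eps-\eps^{-1}\nabla W(u_\eps),
\]
and we assume that, for some $M$ independent of $\eps$,
\begin{equation}\tag{$h$}\label{h}
|u_\eps|+\eps|\nabla u_\eps|+\eps^2|D^2u_\eps|\le M\quad\text{in }\Omega,\qquad
\mu_\eps(\Omega)+\int_\Omega\frac{|f_\eps|^2}{\eps}\le M .
\end{equation}

\begin{theorem}\label{thm:static}
Assume \eqref{h}, and let $\mu_\eps\rightharpoonup\mu$ in $\Omega$. Then $\xi_\eps(u_\eps)\to0$ in $L^1_{loc}(\Omega)$, and $\mu$ is $\sigma$-integral with mean curvature $H\in L^2(\mu)$. Moreover $-(\nabla u_\eps)^Tf_\eps\,dx\rightharpoonup H\mu$, and
\begin{equation}\label{lsc}
\int\varphi|H|^2\,d\mu\le\liminf_{\eps\to0}\int\varphi\,\frac{|f_\eps|^2}\eps\qquad\text{for all }0\le\varphi\in C_c(\Omega).
\end{equation}
\end{theorem}

In particular we obtain a multi-phase version of the Hutchinson--Tonegawa theorem, with no assumption of minimality or stability.

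\begin{cor}\label{cor:crit}
Let $u_\eps:\Omega\to\R^k_+$ be smooth solutions of $\eps^2\Delta u=\nabla W(u)$ with $\mu_\eps(\Omega)$ bounded. Then $\xi_\eps(u_\eps)\to0$ in $L^1_{loc}(\Omega)$, and every limit of $\mu_\eps/\sigma$ is the weight of a stationary integral $(N-1)$-varifold.
\end{cor}

The closest result we know of is due to Bethuel \cite{Bet}. It concerns general multi-well potentials in dimension $N=2$, and gives rectifiability of the concentration set and stationarity of the limit of the potential energy. It gives neither equipartition nor integrality. Minimizers are covered by $\Gamma$-convergence \cite{Bal}.

\begin{remark}
1) By item ($iv$), the flow cannot vanish instantly if at least two phases have positive volume at $t=0$.

2) For $k=2$ and $\Lambda=3$, the pair $(\frac{1+w}2,\frac{1-w}2)$ solves \eqref{P} whenever $w$ solves the scalar Allen--Cahn equation with $|w|\le1$; compare \cite[Section 6]{FSS}. Thus, as in the scalar case, multiplicities larger than one cannot be excluded.

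3) The equality of the coupling constants is used in \eqref{reduction}. We do not treat couplings $\Lambda_{ij}$ that depend on the pair of phases, nor general multi-well potentials. For the latter, transition layers need not be one-dimensional \cite{ABG}.
\end{remark}

Our starting point is the proof of Gibbons' conjecture for $k=2$ by Farina, Sciunzi and Soave \cite{FSS}. They derive universal bounds from Kato's inequality, and then compare solutions in the order that reverses one component. No such order is preserved when $k\ge3$. However, if all components but one are merged into their Euclidean norm, Kato's inequality produces a one-sided solution of the two-component system. This is enough to slide a wall outwards from any region filled by a single phase.

The other ingredients also have precedents. The counting of contact points is modelled on Savin's measure estimate \cite{Sav}. The missing monotonicity formula is replaced by an entropy inequality along the heat flow, which uses only that the averaged stress tensor has rank at least $N-1$. The qualitative consequences of such rank conditions are known from \cite{DDG,ADHR}, and the heat flow was used for dimension estimates in \cite{Sto}. Measures on blow-up profiles go back to \cite{AM}, and our double counting is the mass transport principle, see \cite{AL}. Integrality is obtained through a form of Allard's constancy lemma \cite{All2}. Finally, Theorem \ref{thm:static} is patterned on the scalar theorem of R\"oger and Sch\"atzle \cite{RS} for $N\le3$, from which Sato \cite{Sat} deduced Brakke's inequality.

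\textbf{Structure of the paper.} Section \ref{sec:bounds} contains the a priori bounds. In Section \ref{sec:slide} we show that an entire solution with controlled energy in a large ball is close to a planar wall on a definite portion of that ball. Section \ref{sec:mono} provides the energy control at most points. In Section \ref{sec:1d} the two facts are combined to prove that almost every blow-up is a planar wall. Theorem \ref{thm:static} and Corollary \ref{cor:crit} are proved in Section \ref{sec:varifold}, and Theorem \ref{thm:flow} in Section \ref{sec:flow}.

\section{Universal bounds}\label{sec:bounds}

We begin with a local form, for $k$ components, of \cite[Theorem 1.3]{FSS}.

\begin{lem}\label{lem:univ}
If $\eps^2\Delta u=\nabla W(u)$ in $B_R(x)$, then $|u(x)|^2\le1+C_N\eps^2/R^2$. If $u$ solves \eqref{P}, then $|u|^2\le1+\eps^2/(2t)$.
\end{lem}

\begin{proof}
Let $w:=|u|^2-1$. Since $\Lambda>1$, we have $u\cdot\nabla W(u)\ge(1+w)w$. In the first case Kato's inequality gives $\eps^2\Delta w^+\ge2(w^+)^2$. We compare $w^+$ with the Keller--Osserman supersolution $C_N\eps^2R^2(R^2-|\cdot-x|^2)^{-2}$, as in \cite{Bre}. In the second case $\eps^2(\pa_t-\Delta)w\le-2w^2$ on $\{w>0\}$, and we compare $w$ with $\eps^2/(2t)$.
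\end{proof}

By interior estimates, the pointwise bounds in \eqref{h} therefore hold for stationary solutions at distance at least $\eps$ from $\pa\Omega$, and for solutions of \eqref{P} at times $t\ge\eps^2$.

An \emph{entire solution} is a smooth map $v:\R^N\to\R^k_+$ with $\Delta v=\nabla W(v)$. Every entire solution satisfies $|v|\le1$, and its derivatives obey universal bounds. By the strong maximum principle, each component is either positive or identically zero.

Let $d(u):=\min_i|u-p_i|$. The eigenvalues of $D^2W(p_i)$ are $2$ and $\Lambda-1$. We can thus fix $\eta_0\in(0,1/4)$ and $c_0>0$ such that $D^2W\ge c_0I$ on $\{d\le2\eta_0\}$. The \emph{transition set} of $v$ is $Z=Z(v):=\{d(v)\ge\eta_0\}$. In a ball that misses $Z$, the solution stays near a single $p_i$ and $\Delta|v-p_i|^2\ge2c_0|v-p_i|^2$. Comparison with a radial solution gives
\begin{equation}\label{decay}
d(v(x))\le Ce^{-c\,\dist(x,Z)} .
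\end{equation}
In particular $v\equiv p_i$ for some $i$ if $Z=\emptyset$.

A \emph{wall} is an entire solution of the form
\begin{equation}\label{wall}
y\mapsto a(s+n\cdot y)\,p_i+b(s+n\cdot y)\,p_j,\qquad i\ne j,\quad |n|=1,\quad s\in\R .
\end{equation}
By \eqref{decay}, the limits in \eqref{profile} are attained exponentially fast, and $a',b'$ decay exponentially. The first integral of \eqref{profile} shows that $|\nabla v|^2=2W(v)$ for every wall.

We shall also need to know that little energy is stored near the wells.

\begin{lem}\label{lem:wells}
Assume \eqref{h}, and let $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$. Then, for $0<\eta<\eta_0$,
\[
\limsup_{\eps\to0}\int_{\{d(u_\eps)<\eta\}}\psi\,d\mu_\eps\le C\eta .
\]
\end{lem}

\begin{proof}
Let $\vartheta\ge0$ be a smooth cut-off, equal to $1$ on $[0,\eta_0]$ and to $0$ on $[2\eta_0,\infty)$. Set
\[
X(u):=\vartheta(d)\,\frac{\eta\,(u-p_i)}{\sqrt{\eta^2+d^2}}\quad\text{in }B_{2\eta_0}(p_i),\qquad X:=0\quad\text{elsewhere}.
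\]
Then $|X|\le\eta$, $DX\ge-C\eta I$ and $X\cdot\nabla W\ge0$ everywhere. On $\{d<\eta\}$ we have $DX\ge I/3$ and, by convexity, $X\cdot\nabla W\ge W/3$. Testing the definition of $f_\eps$ with $\psi X(u_\eps)$, we obtain
\[
\frac13\int_{\{d(u_\eps)<\eta\}}\psi\,d\mu_\eps\le C\eta M+\eta\int\big(\psi|f_\eps|+\eps|\nabla\psi||\nabla u_\eps|\big).
\]
The last integral is $O(\sqrt\eps)$ by \eqref{h}.
\end{proof}

\section{Sliding spherical walls}\label{sec:slide}

Let $\cW\subset C^1_{loc}(\R^N;\R^k)$ consist of all walls and of the constants $p_1,\dots,p_k$. This set is compact, and it is invariant under the translations $\tau_yv:=v(y+\cdot)$. For an open set $\cU\supset\cW$ and $B\subset\R^N$ we write
\begin{gather*}
\ee(v):=\tfrac12|\nabla v(0)|^2+W(v(0)),\\
E(v;B):=\int_B\ee(\tau_yv)\,dy,\qquad E_\cU(v;B):=\int_B\one_\cU(\tau_yv)\,\ee(\tau_yv)\,dy .
\end{gather*}
The goal of this section is the following estimate. It is essential that $c_K$ does not depend on $\cU$.

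\begin{prop}\label{prop:portion}
For every $K>0$ there is $c_K>0$ with the following property. Let $\cU\supset\cW$ be open, and let $r$ be large, depending on $K$ and $\cU$. If $v$ is an entire solution, $x\in Z(v)$ and $E(v;B_r(x))\le Kr^{N-1}$, then
\[
E_\cU(v;B_r(x))\ge c_Kr^{N-1}.
\]
\end{prop}

We first consider a solution that has a large ball free of transitions.

\begin{lem}\label{lem:contact}
There is $c_1>0$, and for every open $\cU\supset\cW$ there is $r_\cU\ge1$, such that the following holds. If $v$ is an entire solution and $r:=\dist(x_0,Z(v))\in[r_\cU,\infty)$, then $E_\cU(v;B_{2r}(x_0))\ge c_1r^{N-1}$.
\end{lem}

\begin{proof}
We may assume that $v$ is close to $p_1$ in $B_r(x_0)$. Set
\[
P:=v_1,\qquad Q:=(v_2^2+\dots+v_k^2)^{1/2}.
\]
Both functions take values in $[0,1]$. The function $Q$ is smooth, being positive or identically zero. A direct computation gives
\begin{equation}\label{kato}
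Q\Delta Q=Q\,g(Q,P)+\Big(\sum_{j\ge2}|\nabla v_j|^2-|\nabla Q|^2\Big)+2(\Lambda-1)\sum_{2\le i<j}v_i^2v_j^2 .
\end{equation}
The last two terms are non-negative, so that
\begin{equation}\label{reduction}
\Delta P=g(P,Q),\qquad \Delta Q\ge g(Q,P)\qquad\text{in }\R^N .
\end{equation}
In the rest of the proof $r$ is large and $\kappa:=1/r$.

\emph{Step 1: contact points.} For $z\in B_{r/4}(x_0)$ and $R\ge r/4$, consider
\[
\underline a(y):=a(|y-z|-R)-\kappa,\qquad \overline b(y):=b(|y-z|-R)+\kappa,
\]
and the inequalities
\begin{equation}\label{order}
P>\underline a,\qquad Q<\overline b .
\end{equation}
They hold where $|y-z|\le r/2$, because there $|v-p_1|\le Ce^{-cr}<\kappa$ by \eqref{decay}. They also hold where $|y-z|\ge R+r/4$, because there $\underline a<0$ and $\overline b>1$. In particular they hold in all of $\R^N$ when $R=r/4$.

At any point where \eqref{order} holds, $|v-p_1|\le1-a+b+2\kappa$, with $a$ and $b$ evaluated at $|y-z|-R$. Since $\dist(z,Z)\le5r/4$, the inequalities fail somewhere once $R\ge5r/4+C$. Let $R=R(z)$ be the first radius at which they fail. Then $P\ge\underline a$ and $Q\le\overline b$ in $\R^N$, and one of the two is an equality at some point $x=x(z)$ with $|x-z|>r/2$. We put
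\[
s:=|x-z|-R,\qquad n=n(z):=\frac{x-z}{|x-z|}.
\]

\emph{Step 2: $|s|\le s_0$ for a universal constant $s_0$.} In this step $a$ and $b$ are evaluated at $s$. Suppose that $Q(x)=\overline b(x)$. Then $\Delta Q\le\Delta\overline b$ at $x$. By \eqref{reduction} and $P\ge\underline a^+$,
\[
g\big(b+\kappa,(a-\kappa)^+\big)\le g(b,a)+2(N-1)\kappa\,b' .
\]
Since $((a-\kappa)^+)^2\ge a^2-2a\kappa$, we can divide by $\kappa$ to get
\[
3b^2-1+\Lambda a^2-2\Lambda ab\le2(N-1)b'+C\kappa .
\]
Suppose instead that $P(x)=\underline a(x)$. Then $a-\kappa\ge0$ and $\Delta P\ge\Delta\underline a$ at $x$. Hence $g(a-\kappa,b+\kappa)\ge g(a,b)-2(N-1)\kappa|a'|$, and
\[
3a^2-1+\Lambda b^2-2\Lambda ab\le2(N-1)|a'|+C\kappa .
\]
As $|s|\to\infty$, each left-hand side tends to $2$ or to $\Lambda-1$, while $a',b'\to0$. This proves the claim. It follows that $|x-x_0|\le3r/2+C$, so $B_1(x)\subset B_{2r}(x_0)$.

\emph{Step 3: the solution near a contact point.} Fix $L\ge2$, and let $r$ be large depending on $L$. In $B_{4L}(x)$ we have $\Lambda\underline a\,\overline b\ge c_L>0$ and
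\[
\Delta\underline a=g(\underline a,\overline b)+O(\kappa),\qquad \Delta\overline b=g(\overline b,\underline a)+O(\kappa).
\]
The non-negative functions $\alpha:=P-\underline a$ and $\beta:=\overline b-Q$ satisfy there
\[
g(\underline a,Q)-g(\underline a,\overline b)\le-c_L\beta,\qquad g(\overline b,\underline a)-g(\overline b,P)\le-c_L\alpha .
\]
Together with \eqref{reduction}, this gives
\begin{equation}\label{coop}
\Delta\alpha\le C\alpha-c_L\beta+C\kappa,\qquad \Delta\beta\le C\beta-c_L\alpha+C\kappa\qquad\text{in }B_{4L}(x).
\end{equation}
If $\alpha(x)=0$, the weak Harnack inequality \cite[Theorem 8.18]{GT} yields $\int_{B_{2L}(x)}\alpha\le C_L\kappa$. Testing the first inequality in \eqref{coop} with a cut-off function, we then get $\int_{B_L(x)}\beta\le C_L\kappa$. The case $\beta(x)=0$ is symmetric. Since $|x+y-z|-R=s+n\cdot y+O(L^2\kappa)$ for $|y|\le L$, in both cases
\begin{equation}\label{close}
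\int_{B_L}\Big(|P(x+y)-a(s+n\cdot y)|+|Q(x+y)-b(s+n\cdot y)|\Big)\,dy\le\frac{C_L}r .
\end{equation}

Consider now any sequence of solutions and contact points with $r\to\infty$. Along a subsequence, $\tau_xv$ converges in $C^2_{loc}$ to an entire solution. By \eqref{close}, the limit has $(P,Q)=(a,b)(s+n\cdot y)$ with $|s|\le s_0$. Thus $\Delta Q=g(Q,P)$, and \eqref{kato} forces $v_iv_j\equiv0$ for $2\le i<j$. Hence exactly one of $v_2,\dots,v_k$ is non-zero, and the limit is a wall with $|s|\le s_0$. Consequently, if $r\ge r_\cU$, every contact point $x$ satisfies
\begin{equation}\label{good}
\tau_yv\in\cU\quad\text{and}\quad \ee(\tau_yv)\ge\frac12\min_{[-s_0-1,s_0+1]}(a'^2+b'^2)\qquad\text{for all }y\in B_{1/2}(x).
\end{equation}

\emph{Step 4: counting.} Suppose that $|x(z)-x(z')|\le1$. We apply \eqref{close} with $L=2$ at both points. Since $|a'|$ is bounded below on compact sets, the two affine functions appearing as arguments of $a$ differ by at most $C/r$ in $L^1(B_1(x(z)))$. Therefore $|n(z)-n(z')|\le C/r$. Now $z'=x(z')-|x(z')-z'|\,n(z')$, and $|x(z')-z'|\le2r$. So $z'$ lies within distance $C$ of the line $x(z)+\R\,n(z)$.

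Choose a maximal family of contact points with mutual distances at least $1$. By the above, the corresponding tubes of radius $C$ cover $B_{r/4}(x_0)$. Each tube meets this ball in a set of volume at most $Cr$, so the family has at least $cr^{N-1}$ elements. The lemma follows from \eqref{good}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:portion}]
Let $m(r)$ be the infimum of $r^{1-N}E(v;B_r(x))$ over all entire solutions $v$ and all $x\in Z(v)$. By the gradient bound, $m$ is bounded below by a positive constant on each bounded subset of $[1,\infty)$.

Let $x\in Z(v)$, $0<\delta\le1/8$ and $\delta r\ge r_\cU$. If some $x_0\in B_{r/4}(x)$ has $\dist(x_0,Z)\ge\delta r$, then Lemma \ref{lem:contact} gives
\begin{equation}\label{alt1}
E_\cU(v;B_r(x))\ge c_1\delta^{N-1}r^{N-1}.
\end{equation}
Otherwise, take a maximal $2\delta r$-separated subset of $Z\cap B_{r/2}(x)$. The balls of radius $3\delta r$ about its points cover $B_{r/4}(x)$, so it has at least $(12\delta)^{-N}$ points. The balls of radius $\delta r$ are disjoint, whence
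\begin{equation}\label{alt2}
E(v;B_r(x))\ge12^{-N}\delta^{-1}m(\delta r)\,r^{N-1}.
\end{equation}
Take first $\delta=12^{-N}$ and let $\cU$ be the whole space. We find $m(r)\ge\min\{c_1\delta^{N-1},m(\delta r)\}$ for large $r$. By iteration, $m\ge m_0>0$ on $[1,\infty)$. Now, given $K$, choose $\delta$ such that $12^{-N}\delta^{-1}m_0>K$. Then \eqref{alt2} contradicts the energy bound, and so \eqref{alt1} holds.
\end{proof}

\section{Monotonicity with respect to the scale}\label{sec:mono}

In this section we assume \eqref{h} and fix $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$. Constants may depend on $M$ and $\chi$, but not on $\eps$. Let
\[
G_s(x):=(4\pi s)^{-N/2}e^{-|x|^2/4s},\qquad \rho_s:=G_s*(\chi^2\mu_\eps).
\]
The quantity $\sqrt s\,\rho_s(x)$ is a Gaussian version of the ratio $r^{1-N}\mu_\eps(B_r(x))$ at $r=\sqrt s$. We show that its distribution is almost monotone in $s$. For $\Phi\in C^2(\R)$, set
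\[
S_\Phi(s):=\int_{\R^N}\rho_s\,\Phi\big(\log(\sqrt s\,\rho_s)\big)\,dx,\qquad [\Phi]:=\sup_\R\big(|\Phi'|+|\Phi''|\big).
\]
We set $S_\Phi:=0$ in the trivial case $\chi^2\mu_\eps=0$, which we disregard from now on.

\begin{prop}\label{prop:entropy}
If $\Phi$ is non-decreasing and $[\Phi]<\infty$, then
\[
S_\Phi(s_1)\le S_\Phi(s_2)+C[\Phi]\qquad\text{for all }\eps^2\le s_1\le s_2\le1 .
\]
\end{prop}

The proof uses the stress tensor $T_\eps:=e_\eps I-\eps(\nabla u_\eps)^T\nabla u_\eps$, where $e_\eps=e_\eps(u_\eps)$. It satisfies
\begin{equation}\label{stress}
\dv T_\eps=-(\nabla u_\eps)^Tf_\eps,\qquad -e_\eps I\le T_\eps\le e_\eps I,\qquad \tr T_\eps=(N-2)e_\eps+\frac{2W(u_\eps)}\eps .
\end{equation}
Dropping the index $s$, we define
\[
A:=\rho^{-1}\,G_s*(\chi^2T_\eps),\qquad q:=\nabla\log\rho .
\]
The matrix $A$ is symmetric and $-I\le A\le I$. The function $\rho$ has Gaussian decay, while $A$, $q$ and their derivatives grow at most polynomially. This justifies the integrations by parts below.

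\begin{lem}\label{lem:D}
There is $\delta>0$, independent of $\eps$, such that the function
\[
D:=|\nabla A|^2+|Aq|^2+\one_{\cB}\,|q|^2,\qquad\text{where }\cB:=\{\tr A<N-2+4\delta\},
\]
satisfies $\int_{\eps^2}^1\int_{\R^N}\rho D\,dx\,ds\le C$.
\end{lem}

\begin{proof}
Both $\rho$ and $\rho A$ solve the heat equation, so $(\pa_s-\Delta)(\rho|A|^2)=-2\rho|\nabla A|^2$. Since $|A|^2\le N$, we get $\iint\rho|\nabla A|^2\le NM/2$.

Next, $\rho\,(Aq+\dv A)=G_s*\dv(\chi^2T_\eps)$. By \eqref{stress},
\[
|\dv(\chi^2T_\eps)|^2\le C\chi^2e_\eps\big(\eps^{-1}|f_\eps|^2+e_\eps\big).
\]
The Cauchy--Schwarz inequality then gives $\int\rho|Aq+\dv A|^2\le C$ for every $s$. This controls the second term of $D$.

For the third term, fix $\phi\in C_c^\infty(\R^k)$ equal to $\frac12|u-p_i|^2$ near each $p_i$. On $\R^k_+\cap\{|u|\le M\}$ we have
\[
|\phi|+|\nabla\phi|^2+|\nabla W|^2+|D^2\phi-I|\le CW .
\]
Using $\eps|\nabla u_\eps|\le M$, we find $\eps\Delta(\phi(u_\eps))\ge\eps|\nabla u_\eps|^2-CW(u_\eps)/\eps-\eps|f_\eps|^2$. Hence
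\[
e_\eps\le C_1\frac{W(u_\eps)}\eps+R_\eps,\qquad R_\eps:=\eps\Delta(\phi(u_\eps))+\eps|f_\eps|^2 .
\]
With $5\delta:=2/C_1$, \eqref{stress} gives $\tr T_\eps\ge(N-2+5\delta)e_\eps-5\delta R_\eps$. It follows that $\rho\le5\,G_s*(\chi^2R_\eps)$ on $\cB$. We move the Laplacian onto $G_s$ and $\chi^2$, and use $\int(|\phi(u_\eps)|+|f_\eps|^2)\le C\eps$. This yields
\[
\int_\cB\rho\le C\eps^2/s\qquad\text{for }s\le1 .
\]
By Jensen's inequality, $\int\rho|q|^4\le M\int G_s|\nabla\log G_s|^4\le Cs^{-2}$. Therefore $\int_\cB\rho|q|^2\le C\eps s^{-3/2}$, and the integral of this quantity over $[\eps^2,1]$ is bounded.
\end{proof}

Outside $\cB$, the matrix $A$ has at most one small eigenvalue, so $D$ controls $q$ in all directions but one. The next lemma isolates that direction.

\begin{lem}\label{lem:field}
For each $s$ there is a smooth vector field $\zeta$, defined locally up to sign, with $|\zeta|\le1$ and
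\[
|\nabla\zeta|^2+\big(|q|^2-(\zeta\cdot q)^2\big)+|q\cdot\nabla_\zeta\zeta|\le CD .
\]
\end{lem}

\begin{proof}
Let $\lambda_1\le\dots\le\lambda_N\le1$ be the eigenvalues of $A$. On the closed set
\[
F:=\{\lambda_1\le\delta,\ \tr A\ge N-2+3\delta\}
\]
we have $\lambda_2\ge\tr A-(N-2)-\lambda_1\ge2\delta$. Near each point of $F$, the eigenvalue $\lambda_1$ and a corresponding unit eigenvector $n$ are therefore smooth, with $|\nabla\lambda_1|+|\nabla n|\le C|\nabla A|$.

Let $\gamma_1,\gamma_2:\R\to[0,1]$ be smooth. We take $\gamma_1=1$ on $(-\infty,\delta/2]$ and $\gamma_1=0$ on $[\delta,\infty)$. We take $\gamma_2=0$ on $(-\infty,N-2+3\delta]$ and $\gamma_2=1$ on $[N-2+4\delta,\infty)$. Set
\[
\gamma:=\gamma_1(\lambda_1)\,\gamma_2(\tr A),\qquad \zeta:=\gamma n,
\]
so that $\zeta=0$ outside $F$. Clearly $|\nabla\zeta|\le C|\nabla A|$, and this gives the estimate on $\cB$.

Outside $\cB$ there are two cases. If $\lambda_1\ge\delta/2$, then $|q|\le2|Aq|/\delta$ and the estimate follows. If $\lambda_1<\delta/2$, then $\gamma=1$ and $\nabla\gamma=0$ at the point considered, so $\nabla_\zeta\zeta=\nabla_nn$ is orthogonal to $n$. Only the component of $q$ orthogonal to $n$ then enters the estimate, and its length is at most $|Aq|/(2\delta)$.
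\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Let $\omega:=\rho\,\Phi'\ge0$, where $\Phi$ and its derivatives are evaluated at $\log(\sqrt s\rho)$. Then $\nabla\omega=\rho(\Phi'+\Phi'')q$. By the heat equation and Lemma \ref{lem:field},
\begin{equation}\label{S1}
S_\Phi'=\int\frac\omega{2s}-\int\rho(\Phi'+\Phi'')|q|^2\ge\int\frac\omega{2s}-\int(\zeta\cdot\nabla\omega)(\zeta\cdot q)-C[\Phi]\int\rho D .
\end{equation}
The fields $(\zeta\cdot q)\zeta$ and $Y:=\zeta\dv\zeta-\nabla_\zeta\zeta$ are even in $\zeta$, hence globally defined. Integrating by parts,
\begin{equation}\label{S2}
-\int(\zeta\cdot\nabla\omega)(\zeta\cdot q)=\int\omega\,\nabla^2\log\rho\,(\zeta,\zeta)+2\int\omega\,q\cdot\nabla_\zeta\zeta+\int\omega\,q\cdot Y .
\end{equation}

The function $e^{|x|^2/4s}\rho$ is a positive superposition of exponentials of linear functions, so it is log-convex. Thus $\nabla^2\log\rho\ge-I/(2s)$, which is the Euclidean case of Hamilton's inequality \cite{Ham}. The first term on the right of \eqref{S2} is therefore at least $-\int\omega/(2s)$. The second is at least $-C[\Phi]\int\rho D$, by Lemma \ref{lem:field}.

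For the third term, write $\omega q=\nabla(\Psi(\rho))$, where
\[
\Psi(\rho):=\int_0^\rho\Phi'\big(\log(\sqrt s\,r)\big)\,dr,\qquad 0\le\Psi(\rho)\le[\Phi]\rho .
\]
The second derivatives of $\zeta$ cancel in the divergence of $Y$:
\[
\dv Y=(\dv\zeta)^2-\sum_{i,j}\pa_i\zeta_j\,\pa_j\zeta_i .
\]
Hence $\int\omega\,q\cdot Y=-\int\Psi(\rho)\dv Y\ge-C[\Phi]\int\rho D$.

Inserting these bounds in \eqref{S1}, we obtain $S_\Phi'\ge-C[\Phi]\int\rho D$. We conclude by Lemma \ref{lem:D}.
\end{proof}

\section{$1$-dimensional symmetry of the blow-ups}\label{sec:1d}

We continue to assume \eqref{h}. Fix $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$, and choose $\chi$ as in Section \ref{sec:mono} with $\chi=1$ near $\supp\psi$. The blow-ups
\[
v_{\eps,x}:=(\chi u_\eps)(x+\eps\,\cdot),\qquad x\in\R^N,
\]
belong to the set $\cX$ of maps $v:\R^N\to\R^k_+$ for which $|v|$, $|\nabla v|$ and the Lipschitz constant of $\nabla v$ are bounded by a suitable fixed number. With the $C^1_{loc}$ topology, $\cX$ is compact, metrizable and translation invariant.

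Let $\nu_\eps$ be the image of $\psi\mu_\eps$ under $x\mapsto v_{\eps,x}$. Along a subsequence, $\nu_\eps$ converges weakly to a finite measure $\nu$ on $\cX$.

\begin{prop}\label{prop:walls}
$\nu$-almost every $v\in\cX$ is a wall.
\end{prop}

We first collect the properties of $\nu$.

\begin{lem}\label{lem:nu}
The following hold.
\begin{itemize}
\item[($i$)] $\nu$-almost every $v$ is an entire solution with $Z(v)\ne\emptyset$.
\item[($ii$)] $\int\log\big(1+r^{1-N}E(v;B_r)\big)\,d\nu\le C$, with $C$ independent of $r\ge1$.
\item[($iii$)] For all Borel sets $\cA,\cA'\subset\cX$ and all $r>0$,
\[
\int_\cA\int_{B_r}\one_{\cA'}(\tau_yv)\,\ee(\tau_yv)\,dy\,d\nu=\int_{\cA'}\int_{B_r}\one_{\cA}(\tau_yv)\,\ee(\tau_yv)\,dy\,d\nu .
\]
\end{itemize}
\end{lem}

\begin{proof}
($i$) For $\varphi\in C_c^\infty(B_L;\R^k)$, the function
\[
F(v):=\Big|\int\nabla v:\nabla\varphi+\nabla W(v)\cdot\varphi\Big|^2
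\]
is continuous on $\cX$. For $x\in\supp\psi$ and small $\eps$ we have $F(v_{\eps,x})\le C\eps^2\int_{B_L}|f_\eps(x+\eps y)|^2dy$. As $e_\eps\le C/\eps$, it follows that $\int F\,d\nu_\eps\le C\eps^2$, and so $F=0$ $\nu$-a.e. Letting $\varphi$ range over a countable dense set, we see that $\nu$-a.e.\ $v$ is an entire solution. By Lemma \ref{lem:wells}, the open set $\{d(v(0))<\eta\}$ has $\nu$-measure at most $C\eta$. Thus the constants $p_i$ carry no mass, and \eqref{decay} gives the claim.

($ii$) Apply Proposition \ref{prop:entropy} with $\Phi(\ell)=\log(1+e^\ell)$, $s_1=s:=(r\eps)^2$ and $s_2=1$. Since $\rho_1\le M$, we get
\[
\int G_s*\log(1+\sqrt s\,\rho_s)\ \chi^2d\mu_\eps=S_\Phi(s)\le C .
\]
For $x\in\supp\psi$ and small $\eps$, we have $\sqrt s\,\rho_s\ge c\,r^{1-N}E(v_{\eps,x};B_r)$ on $B_{\sqrt s}(x)$, with $c=c(N)>0$. Therefore the left-hand side is at least $c\int\log(1+r^{1-N}E(v;B_r))\,d\nu_\eps$, for a smaller $c(N)$. We let $\eps\to0$.

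($iii$) Near $\supp\psi$ we have $e_\eps(x)=\eps^{-1}\ee(v_{\eps,x})$, and moreover $\tau_yv_{\eps,x}=v_{\eps,x+\eps y}$. For $F\in C(\cX)$ and fixed $y$, a change of variables gives, for small $\eps$,
\[
\int F(\tau_yv)\,\ee(\tau_yv)\,d\nu_\eps=\int F(v_{\eps,x})\,\ee(\tau_{-y}v_{\eps,x})\,\psi(x-\eps y)\,d\mu_\eps(x).
\]
In the limit, $\int F(\tau_yv)\,\ee(\tau_yv)\,d\nu=\int F(v)\,\ee(\tau_{-y}v)\,d\nu$. This is an equality of finite measures, so it holds for all bounded Borel $F$. We take $F(v)=\one_{\cA'}(v)\one_\cA(\tau_{-y}v)$ and integrate over $y\in B_r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walls}]
By Lemma \ref{lem:nu}($i$) it suffices to show that $m:=\nu(\cX\setminus\cW)$ vanishes. Suppose that $m>0$. By item ($ii$), there is $K$ such that
\[
\nu\{E(v;B_r)>Kr^{N-1}\}\le m/4\qquad\text{for every }r\ge1 .
\]
Let $\cA_r$ be the set of entire solutions $v\in\cX\setminus\cW$ with $E(v;B_r)\le Kr^{N-1}$ and $Z(v)\cap\overline B_{r/2}\ne\emptyset$. By item ($i$), $\nu(\cA_r)\ge m/2$ for large $r$.

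Let $\cU\supset\cW$ be open, and let $r$ be large. We apply item ($iii$) with $\cA=\cA_r$ and $\cA'=(\cU\cap\cX)\setminus\cW$.

If $v\in\cA_r$, no translate of $v$ lies in $\cW$. The inner integral on the left is then $E_\cU(v;B_r)$. By Proposition \ref{prop:portion}, applied in a ball of radius $r/2$, this is at least $c\,r^{N-1}$, where $c>0$ depends on $K$ but not on $\cU$.

On the right, the set $\{y\in B_r:\tau_yv\in\cA_r\}$ is covered by at most $3^N$ balls of radius $r$ centred at points of the set. Each of these balls carries energy at most $Kr^{N-1}$. We obtain
\[
c\,m/2\le3^NK\,\nu\big((\cU\cap\cX)\setminus\cW\big).
\]
Since $\cW$ is closed, the right-hand side tends to $0$ as $\cU$ decreases to $\cW$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:rank}
There are measurable unit vector fields $n_\eps$ such that
\begin{equation}\label{rankone}
\eps(\nabla u_\eps)^T\nabla u_\eps-e_\eps\,n_\eps\otimes n_\eps\to0\qquad\text{in }L^1_{loc}(\Omega).
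\end{equation}
In particular, taking traces, $\xi_\eps(u_\eps)\to0$ in $L^1_{loc}(\Omega)$.
\end{cor}

\begin{proof}
Choose $n_\eps(x)$ measurably so as to minimize the norm of the matrix in \eqref{rankone}. Consider
\[
F(v):=\min_{|n|=1}\Big|\frac{(\nabla v)^T\nabla v\,(0)}{\ee(v)}-n\otimes n\Big|,
\]
extended by $0$ where $\ee(v)=0$. This function is bounded. It is continuous on the open set $\{\ee>0\}$, which contains the walls, and it vanishes on the walls. By Proposition \ref{prop:walls}, $\int F\,d\nu_\eps\to0$. Since $\psi$ and the subsequence are arbitrary, \eqref{rankone} follows.
\end{proof}

\section{The limit varifold}\label{sec:varifold}

We now work under the assumptions of Theorem \ref{thm:static}. Let $V_\eps$ be the $(N-1)$-varifold with weight $\mu_\eps$ and tangent planes $n_\eps^\perp$. Along a subsequence, $V_\eps$ converges to a varifold $V$ with weight $\mu$. By \eqref{rankone} and \eqref{stress}, its first variation is
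\begin{equation}\label{firstvar}
\delta V(X)=\lim_{\eps\to0}\int T_\eps:\nabla X=\lim_{\eps\to0}\int X\cdot(\nabla u_\eps)^Tf_\eps .
\end{equation}
Corollary \ref{cor:rank} also gives $\eps|\nabla u_\eps|^2dx\rightharpoonup\mu$. Hence $|\delta V(X)|\le\sqrt M\,\|X\|_{L^2(\mu)}$, that is, $\delta V=-H\mu$ with $H\in L^2(\mu)$.

\begin{lem}\label{lem:rect}
$V$ is rectifiable.
\end{lem}

\begin{proof}
By Allard's theorem (\cite[5.5]{All1}, see also \cite[\S40, \S42]{Sim}), a varifold with locally bounded first variation is rectifiable if its upper density is positive almost everywhere with respect to its weight. So we have to show that
\[
\mathcal N:=\{x:\ \mu(B_r(x))=o(r^{N-1})\text{ as }r\to0\}
\]
is $\mu$-negligible.

Fix $\chi$ as in Section \ref{sec:mono}. For $K\ge1$, let $\Phi_K$ be non-decreasing, equal to $0$ on $(-\infty,-2K]$ and to $1$ on $[-K,\infty)$, with $[\Phi_K]\le C/K$. Set $h_K(r):=1-\Phi_K(\log r)$, with $h_K(0):=1$, and
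\[
J_\eps(s):=\int\rho_s\,h_K(\sqrt s\,\rho_s)=\iint G_1(y)\,h_K\big(\sqrt s\,\rho_s(x+\sqrt s\,y)\big)\,dy\ \chi^2(x)\,d\mu_\eps(x).
\]
Since $\int\rho_s$ is constant, Proposition \ref{prop:entropy} gives $J_\eps(s)\le J_\eps(\eps^2)+C/K$ for $\eps^2\le s\le1$.

Let $\eta>0$, and suppose that $d(u_\eps(x))\ge\eta$ and $\chi(x)\ge\eta$. By the gradient bound, $\chi^2e_\eps\ge c_\eta/\eps$ on $B_{c_\eta\eps}(x)$. Hence $\eps\rho_{\eps^2}(x+\eps y)\ge c'_\eta e^{-|y|^2/2}$. At such points, the inner integral in $J_\eps(\eps^2)$ tends to $0$ as $K\to\infty$, uniformly in $x$ and $\eps$. By Lemma \ref{lem:wells}, the remaining points contribute at most $C\eta+o(1)$. As $\eta$ is arbitrary,
\[
\omega_K:=\limsup_{\eps\to0}J_\eps(\eps^2)+C/K\to0\qquad\text{as }K\to\infty .
\]
Let $\bar\rho_s:=G_s*(\chi^2\mu)$. Letting $\eps\to0$ with $s\in(0,1]$ fixed, we get by dominated convergence
\[
\iint G_1(y)\,h_K\big(\sqrt s\,\bar\rho_s(x+\sqrt s\,y)\big)\,dy\ \chi^2(x)\,d\mu(x)\le\omega_K .
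\]
If $x\in\mathcal N$, then $\sqrt s\,\bar\rho_s(x+\sqrt s\,y)\to0$ as $s\to0$, for every $y$. Fatou's lemma yields $\int_{\mathcal N}\chi^2d\mu\le\omega_K$, and we let $K\to\infty$.
\end{proof}

We can thus write $\mu=\Theta\,\cH^{N-1}\llcorner\Sigma$, with $\Sigma$ countably rectifiable and $\Theta>0$.

\begin{lem}\label{lem:int}
$\Theta/\sigma$ is an integer $\mu$-almost everywhere.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to a hyperplane.} We may assume that $\eps^{-1}|f_\eps|^2dx$ converges to a measure $\lambda$. At $\mu$-a.e.\ point $x_0$, the varifold $V$ has a tangent plane with multiplicity $\Theta(x_0)$, and $\lambda(B_r(x_0))=O(r^{N-1})$. The rescaling $u_\eps(x_0+r\,\cdot)$ replaces $\eps$ by $\eps/r$. It preserves the pointwise bounds in \eqref{h}, and it multiplies the two integrals there by $r^{1-N}$ and $r^{3-N}$ respectively.

By a diagonal argument and a rotation, we may therefore assume that \eqref{h} holds in $\Omega=B_3$, and that $V$ is the hyperplane $\{x_N=0\}$ with constant multiplicity $\Theta$. We write $x=(x',x_N)$ and $n_0:=(0,\dots,0,1)$. We fix $\psi$ as in Section \ref{sec:1d}, with $\psi=1$ on $B_2$. The convergence of the varifolds and \eqref{rankone} give
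\begin{equation}\label{tangential}
\int\psi\,\eps|\nabla_{x'}u_\eps|^2\to0 .
\end{equation}
Hence $\nu$ is concentrated on the walls \eqref{wall} with $n=\pm n_0$.

\emph{Step 2: the energy of most vertical lines is close to $\Theta$.} Let $I_\eps(x'):=\int\psi e_\eps\,dx_N$. For $j,l<N$, set
\[
P_{jl}:=\int\psi\,\eps\,\pa_ju_\eps\cdot\pa_lu_\eps\,dx_N,\qquad b_j:=\int\big(\dv(\psi T_\eps)\big)_j\,dx_N .
\]
Then $\pa_jI_\eps=b_j+\sum_l\pa_lP_{jl}$. All these functions are supported in a fixed ball of $\R^{N-1}$. The $b_j$ are bounded in $L^1$, and $P_{jl}\to0$ in $L^1$ by \eqref{tangential}. If $\Gamma$ is the fundamental solution of the Laplacian in $\R^{N-1}$, we have
\[
I_\eps=\sum_j\pa_j\Gamma*b_j+\sum_{j,l}\pa_j\pa_l(\Gamma*P_{jl}).
\]
The second sum tends to $0$ in distributions. It also tends to $0$ in measure, by the weak $(1,1)$ estimate of Calder\'on and Zygmund. The first sum is precompact in $L^1_{loc}$, so it converges in $L^1_{loc}$ to the distributional limit $\Theta\,\psi(\cdot,0)$ of $I_\eps$. Therefore $I_\eps\to\Theta$ in measure on $\{|x'|<1\}$.

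\emph{Step 3: counting the walls on a line.} Call $x\in B_{3/2}$ an \emph{$L$-centre} if $v_{\eps,x}$ is at distance less than $L^{-2}$, in $C^1(\overline B_L)$, from a wall with $n=\pm n_0$ and $s=0$. Let $R_{\eps,L}$ be the set of points with $|x'|<1$ that are not within distance $\eps L/4$ of an $L$-centre on the same vertical line.

Consider the maps $v\in\cX$ such that $\tau_{hn_0}v$ has the above closeness property for some $|h|<L/4$. They form an open set, which contains all walls in $\cX$ with $n=\pm n_0$ and $|s|<L/4$. Moreover, $\int_{\{|x_N|\ge1/2\}}\psi\,d\mu_\eps\to0$. By Step 1 it follows that
\[
\lim_{L\to\infty}\limsup_{\eps\to0}\int_{R_{\eps,L}}\psi\,d\mu_\eps=0 .
\]
Let $L=L_\eps\to\infty$ so slowly that these integrals tend to $0$ and $\eps L_\eps\to0$. By Fubini's theorem and Step 2, we can choose vertical lines $\{x'=x'_\eps\}$, with $|x_\eps'|<1$, such that $I_\eps(x'_\eps)\to\Theta$ and the contribution of $R_{\eps,L}$ to $I_\eps(x'_\eps)$ tends to $0$.

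At an $L$-centre, $u_\eps$ stays away from the wells, whereas a wall approaches them far from its midplane. So two $L$-centres on the chosen line at distance less than $\eps L$ are in fact at distance at most $C\eps$. Take a maximal family of $L$-centres on the line with mutual distances at least $\eps L$, and let $m_\eps$ be its cardinality. The open intervals of length $\eps L$ centred at these points are disjoint, and they cover the line outside $R_{\eps,L}$. Each of them contributes $\sigma+o(1)$ to $I_\eps(x'_\eps)$, uniformly. Hence
\[
\Theta=m_\eps\big(\sigma+o(1)\big)+o(1),
\]
and $\Theta/\sigma$ is an integer.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:static}]
The discrepancy tends to $0$ by Corollary \ref{cor:rank}, and $\mu$ is $\sigma$-integral by Lemmas \ref{lem:rect} and \ref{lem:int}. In particular $V$ and $H$ are determined by $\mu$, so \eqref{firstvar} holds along the whole sequence. The fields $-(\nabla u_\eps)^Tf_\eps$ are bounded in $L^1$, hence they converge to $H\mu$ as measures. For $X\in C_c(\Omega;\R^N)$ and $0\le\varphi\in C_c(\Omega)$, the Cauchy--Schwarz inequality gives
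\[
\Big|\int\varphi\,X\cdot H\,d\mu\Big|^2\le\Big(\liminf_{\eps\to0}\int\varphi\,\frac{|f_\eps|^2}\eps\Big)\int\varphi|X|^2d\mu .
\]
Letting $X\to H$ in $L^2(\mu)$, we obtain \eqref{lsc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
By Lemma \ref{lem:univ}, assumption \eqref{h} holds with $f_\eps=0$ in every open set compactly contained in $\Omega$. Theorem \ref{thm:static} applies and gives $H=0$.
\end{proof}

\section{Motion by mean curvature}\label{sec:flow}

We deduce Theorem \ref{thm:flow} from Theorem \ref{thm:static} by the scheme of \cite{Ilm,Sat}. Maps on $\T^N$ are regarded as periodic maps on $\R^N$.

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Here $f_\eps=\eps\,\pa_tu_\eps$. For every $C^1$ function $\varphi$,
\begin{equation}\label{local}
\begin{gathered}
\frac d{dt}\int\varphi\,e_\eps=\int\pa_t\varphi\,e_\eps-\mathcal D_\eps(t),\\
\mathcal D_\eps(t):=\int\Big(\varphi\,\frac{|f_\eps|^2}\eps+\nabla\varphi\cdot(\nabla u_\eps)^Tf_\eps\Big).
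\end{gathered}
\end{equation}
Taking $\varphi=1$, we see that the energy stays below $E_0$, and that $F_\eps(t):=\eps^{-1}\int|f_\eps(\cdot,t)|^2$ satisfies $\int_0^\infty F_\eps\le E_0$. By Lemma \ref{lem:univ}, Theorem \ref{thm:static} applies to $u_\eps(\cdot,t_\eps)$ whenever $t_\eps\ge\eps^2$ and $F_\eps(t_\eps)$ is bounded.

($i$) By \eqref{local}, for each $\varphi\in C^1(\T^N)$ the functions $t\mapsto\int\varphi\,e_\eps$ have uniformly bounded variation on bounded intervals. Helly's theorem and a diagonal argument give a subsequence along which the measures converge for every $t\ge0$.

Fix $K>0$. By Theorem \ref{thm:static} and an argument by contradiction, $\int|\xi_\eps(u_\eps(\cdot,t))|\to0$ uniformly over the times $t\ge\eps^2$ with $F_\eps(t)\le K$. The other times form a set of measure at most $\eps^2+E_0/K$, on which $\int|\xi_\eps|\le E_0$. We let $\eps\to0$ and then $K\to\infty$.

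($ii$) By Fatou's lemma, $F(t):=\liminf_\eps F_\eps(t)$ satisfies $\int_0^\infty F\le E_0$. If $t>0$ and $F(t)<\infty$, we apply Theorem \ref{thm:static} along a subsequence realizing the lower limit. Then $\mu_t$ is $\sigma$-integral and $\int|H_t|^2d\mu_t\le F(t)$. The subsequence can be selected measurably in $t$, so $t\mapsto H_t\mu_t$ is measurable.

($iii$) Assume first that $\varphi>0$. Then $\mathcal D_\eps\ge cF_\eps-C$ on $[t_1,t_2]$, with $c>0$. If $\liminf_\eps\mathcal D_\eps(t)$ is finite, $F_\eps(t)$ is therefore bounded along a subsequence realizing it. Theorem \ref{thm:static} gives, for a.e.\ $t$,
\[
\liminf_{\eps\to0}\mathcal D_\eps(t)\ge\int\big(\varphi|H_t|^2-\nabla\varphi\cdot H_t\big)\,d\mu_t .
\]
We integrate \eqref{local} over $[t_1,t_2]$ and apply Fatou's lemma. For $\varphi\ge0$, we use the result for $\varphi+\eta$ and let $\eta\downarrow0$, which is allowed by ($ii$).

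($iv$) Let $\phi_i\in C_c^\infty(B_{2\eta_0}(p_i))$, with $0\le\phi_i\le1$ and $\phi_i=1$ near $p_i$. On $\R^k_+$ we have
\[
|\nabla\phi_i|^2\le CW,\qquad \Big|u-\sum_i\phi_i(u)p_i\Big|^2\le CW(u).
\]
The first bound gives $|\nabla(\phi_i(u_\eps))|\le Ce_\eps$ and, by the Cauchy--Schwarz inequality,
\[
\|\phi_i(u_\eps(\cdot,t))-\phi_i(u_\eps(\cdot,s))\|_{L^1}\le CE_0|t-s|^{1/2}.
\]
By the Arzel\`a--Ascoli theorem, along a further subsequence $\phi_i(u_\eps(\cdot,t))$ converges in $L^1$ for every $t\ge0$. By the second bound, $u_\eps(\cdot,t)$ then converges in $L^2$. The limit takes values in $\{p_1,\dots,p_k\}$, since $\int W(u_\eps)\le\eps E_0$. This defines the sets $\Omega_i(t)$ and proves their continuity in time. It also gives $\cH^{N-1}\llcorner\pa^*\Omega_i(t)\le C\mu_t$. Whenever $\mu_t=\sigma\theta\,\cH^{N-1}\llcorner\Sigma$ with $\theta\ge1$, the reduced boundaries thus lie in $\Sigma$ up to $\cH^{N-1}$-null sets. The last assertion follows.
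\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Aftalion and C. Sourdis. Interface layer of a two-component Bose--Einstein condensate. {\em Commun. Contemp. Math.}, 19:1650052, 2017.

\bibitem{ABCP} S. Alama, L. Bronsard, A. Contreras and D. E. Pelinovsky. Domain walls in the coupled Gross--Pitaevskii equations. {\em Arch. Ration. Mech. Anal.}, 215:579--610, 2015.

\bibitem{ABG} S. Alama, L. Bronsard and C. Gui. Stationary layered solutions in $\R^2$ for an Allen--Cahn system with multiple well potential. {\em Calc. Var. Partial Differential Equations}, 5:359--390, 1997.

\bibitem{AM} G. Alberti and S. M\"uller. A new approach to variational problems with multiple scales. {\em Comm. Pure Appl. Math.}, 54:761--825, 2001.

\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. {\em Electron. J. Probab.}, 12:1454--1508, 2007.

\bibitem{All1} W. K. Allard. On the first variation of a varifold. {\em Ann. of Math. (2)}, 95:417--491, 1972.

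\bibitem{All2} W. K. Allard. An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled. {\em Proc. Sympos. Pure Math.}, 44:1--28, 1986.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler. Dimensional estimates and rectifiability for measures satisfying linear PDE constraints. {\em Geom. Funct. Anal.}, 29:639--658, 2019.

\bibitem{Bal} S. Baldo. Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 7:67--90, 1990.

\bibitem{Bet} F. Bethuel. Asymptotics for two-dimensional vectorial Allen--Cahn systems. {\em Acta Math.}, 234, 2025.

\bibitem{Bra} K. A. Brakke. {\em The Motion of a Surface by Its Mean Curvature}. Princeton University Press, 1978.

\bibitem{Bre} H. Brezis. Semilinear equations in $\R^N$ without condition at infinity. {\em Appl. Math. Optim.}, 12:271--282, 1984.

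\bibitem{BR} L. Bronsard and F. Reitich. On three-phase boundary motion and the singular limit of a vector-valued Ginzburg--Landau equation. {\em Arch. Ration. Mech. Anal.}, 124:355--379, 1993.

\bibitem{CY} L.-Q. Chen and W. Yang. Computer simulation of the domain dynamics of a quenched system with a large number of nonconserved order parameters: the grain-growth kinetics. {\em Phys. Rev. B}, 50:15752--15756, 1994.

\bibitem{DDG} G. De Philippis, A. De Rosa and F. Ghiraldin. Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies. {\em Comm. Pure Appl. Math.}, 71:1123--1148, 2018.

\bibitem{FC} D. Fan and L.-Q. Chen. Computer simulation of grain growth using a continuum field model. {\em Acta Mater.}, 45:611--622, 1997.

\bibitem{FSS} A. Farina, B. Sciunzi and N. Soave. Monotonicity and rigidity of solutions to some elliptic systems with uniform limits. arXiv:1704.06430, 2017.

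\bibitem{FM} J. Fischer and A. Marveggio. Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow. {\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}, 41:1117--1178, 2024.

\bibitem{GT} D. Gilbarg and N. S. Trudinger. {\em Elliptic Partial Differential Equations of Second Order}. Springer, second edition, 1983.

\bibitem{Ham} R. S. Hamilton. A matrix Harnack estimate for the heat equation. {\em Comm. Anal. Geom.}, 1:113--126, 1993.

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa. Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. {\em Calc. Var. Partial Differential Equations}, 10:49--84, 2000.

\bibitem{Ilm} T. Ilmanen. Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature. {\em J. Differential Geom.}, 38:417--461, 1993.

\bibitem{LS} T. Laux and T. M. Simon. Convergence of the Allen--Cahn equation to multiphase mean curvature flow. {\em Comm. Pure Appl. Math.}, 71:1597--1647, 2018.

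\bibitem{Mod} L. Modica. A gradient bound and a Liouville theorem for nonlinear Poisson equations. {\em Comm. Pure Appl. Math.}, 38:679--684, 1985.

\bibitem{RS} M. R\"oger and R. Sch\"atzle. On a modified conjecture of De Giorgi. {\em Math. Z.}, 254:675--714, 2006.

\bibitem{Sat} N. Sato. A simple proof of convergence of the Allen--Cahn equation to Brakke's motion by mean curvature. {\em Indiana Univ. Math. J.}, 57:1743--1751, 2008.

\bibitem{Sav} O. Savin. Regularity of flat level sets in phase transitions. {\em Ann. of Math. (2)}, 169:41--78, 2009.

\bibitem{Sim} L. Simon. {\em Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem{Smy} P. Smyrnelis. Gradient estimates for semilinear elliptic systems and other related results. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 145:1313--1331, 2015.

\bibitem{Sto} D. Stolyarov. Dimension estimates for vector-valued measures with restricted spectrum. {\em J. Funct. Anal.}, 284, 2023.

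\bibitem{Ton} Y. Tonegawa. Integrality of varifolds in the singular limit of reaction-diffusion equations. {\em Hiroshima Math. J.}, 33:323--341, 2003.

\end{thebibliography}
\end{document}
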